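\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath,fullpage}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\polylog}{\mathsf{polylog}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\wPsi}{\widetilde{\Psi}}

\title{Submodular and Convex Minimization in $n^{5/2+o(1)}$ Arithmetic Operations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm that minimizes a convex function in $n$ dimensions to accuracy $\eps$ with $\Ot(n)$ subgradient queries and $n^{5/2+o(1)}\polylog(1/\eps)$ further arithmetic operations. The best published bound on the number of operations is cubic [Lee, Sidford and Wong, FOCS 2015; Jiang et al., STOC 2020]. It follows that an integer-valued submodular function on $n$ elements, with values bounded by $U$, can be minimized with $\Ot(n^2)$ evaluation queries and $n^{5/2+o(1)}\polylog(U)$ further operations. The algorithm is a new cutting plane method that spends much less per cut than one matrix-vector product costs. It computes its query points from nested random sketches, and adds Gaussian noise that keeps the oracle from adapting to them.
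\end{abstract}

\section{Introduction}

A set function $f:2^V\to\R$ is \emph{submodular} if $f(X)+f(Y)\ge f(X\cup Y)+f(X\cap Y)$ for all $X,Y\subseteq V$. In submodular function minimization (SFM) we have an evaluation oracle for such a function on $n=|V|$ elements, and we seek a set of least value. Minimum cut and matroid intersection are special cases. An algorithm for SFM is measured by the queries it makes, the rounds in which it makes them, and the computation it performs between them.

For the first two measures, Chakrabarty, Graur, Jiang and Sidford \cite{CGJS22} proved that deterministic algorithms need $\Omega(n\log n)$ queries, and that algorithms making polynomially many queries need $\Omega(n/\log n)$ rounds on real-valued functions. This paper concerns the third measure.

The fastest algorithms for SFM apply a cutting plane method to the Lov\'asz extension of $f$ \cite{GLS81,Lov83}. Vaidya's method \cite{Vai96} needs only a nearly linear number of cuts. Lee, Sidford and Wong \cite{LSW15} reduced the work per cut to $\Ot(n^2)$, and Jiang, Lee, Song and Wong \cite{JLSW20} reduced it to $O(n^2)$.\footnote{The notation $\Ot(\cdot)$ hides factors polylogarithmic in $n$ and in the range and accuracy parameters.} For integer-valued functions this gives $\Ot(n^2)$ queries and $\Ot(n^3)$ operations. Ene and Nguyen \cite{EN26} recently obtained the same bounds with no dependence on the range.

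The cubic term has looked hard to avoid, since it pays for just one matrix-vector product per cut. Indeed, \cite{JLSW20} conjecture that cubic time is necessary for finding a point in a convex set given by a separation oracle. We show that it is not necessary for minimization.

\subsection{Our Results}

\begin{theorem}[Submodular minimization]\label{thm:sfm}
Let $f:2^V\to\mathbb{Z}$ be submodular with $|V|=n$ and $|f|\le U$. There is a randomized algorithm that finds a minimizer of $f$ with high probability, using $n^2\polylog(nU)$ evaluation queries and $n^{5/2+o(1)}\polylog(nU)$ further arithmetic operations.
\end{theorem}

Theorem~\ref{thm:sfm} follows from a result on general convex functions.

\begin{theorem}[Convex minimization]\label{thm:convex}
Let $P\subseteq\R^n$ be a convex set with $B(0,1)\subseteq P\subseteq B(0,R)$, given by a separation oracle. Let $f:P\to[-1,1]$ be convex, given by an oracle for values and subgradients, and let $0<\eps<1$. There is a randomized algorithm that with high probability finds $x\in P$ with $f(x)\le\inf_Pf+\eps$. It uses $n\,\polylog(nR/\eps)$ oracle calls and $n^{5/2+o(1)}\polylog(nR/\eps)$ further arithmetic operations.
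\end{theorem}

The number of oracle calls in Theorem~\ref{thm:convex} is optimal up to logarithmic factors \cite{NY83}. The exponent we prove is $\frac12+\omega_*$, where $\omega_*$ is the exponent of multiplying an $n\times\sqrt n$ matrix by a $\sqrt n\times n$ matrix. Uzna\'nski \cite{Uzn26}, building on \cite{Ope26}, recently showed that $\omega_*=2$. With the earlier bound $\omega_*\le2.042776$ \cite{ADV25}, both theorems hold with exponent $2.543$.

\subsection{Our Techniques}

\head{Recap of Previous Methods.}
A cutting plane method gets its next query point by multiplying the latest cut by a dense matrix. These products cannot be batched, because each cut arrives only after the previous product is known. Solvers for explicit linear programs avoid a similar cost by sampling or sketching \cite{CLS19,LSZ19}. An oracle, however, sees the error that a sketch leaves in the query point. If the function grows like the Euclidean norm, for example, its subgradient points along that error. The next cut then depends on the sketch, and the usual guarantees for the sketch no longer apply.

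\head{Ideas Behind Our Algorithm.}
We reduce minimization to finding a very distant point in an unbounded convex set $K$ that contains a known ball. The algorithm keeps all its cuts $a_k$, a matrix $M$ to which each cut adds $a_ka_k^\top$, and a linear combination of the cuts that nearly cancels. As long as the coefficients stay positive, this combination bounds $\det M$, and hence the number of cuts. We keep them positive with a hyperbolic cosine potential. A new cut $g$ hardly raises the potential if $\ip gu$ is small or negative, where $u$ is the gradient of the potential.

To find such a cut we keep a Gaussian distribution, centered at a point $v$, most of whose mass lies in $K$. We shift it along $u$, widen it by a factor $1+1/\sqrt n$, and query samples from it. If a sample falls outside $K$, Gaussian concentration shows that the returned cut is of the required kind. Otherwise we adopt the wider distribution. After $\Ot(\sqrt n)$ such moves, its samples are the distant points we want.

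\head{Sketching and Hiding.}
We compute exactly only once in about $\sqrt n$ steps. In between, the potential is bounded by a quadratic function, which we bound in turn using a chain of sketches. A sketch that lives for $a$ steps has $\Ot(a\sqrt n)$ rows. Each link of the chain therefore costs about $n^{3/2}$ operations per step.

The Gaussian noise in the queries also protects the sketches. Apart from a low-dimensional part, the sketches displace a query by a vector whose squared length, in units of the noise, is $\Ot(\sqrt n)$. So each query reveals $\Ot(\sqrt n)$ bits about them, and $a$ queries reveal $\Ot(a\sqrt n)$ bits. Our sketches fail on a fixed subspace with probability exponentially small in their number of rows, which outweighs this leak.

\head{Limitations and Open Questions.}
We do not narrow the gap between the query lower bound of \cite{CGJS22} and the known upper bounds. Our bounds are weakly polynomial, and their dependence on $\log(1/\eps)$ is a larger power than in \cite{JLSW20}. We count operations on exact real numbers and do not analyze bit complexity. We also need a known interior point, so the conjecture of \cite{JLSW20} on the feasibility problem is not refuted. It would be interesting to make Theorem~\ref{thm:sfm} strongly polynomial, or to reach matrix multiplication time in Theorem~\ref{thm:convex}.

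\subsection{Further Related Work}

\noindent\textbf{Rescaling and Balancing.}
Growing a determinant while keeping a nearly cancelling combination of cuts is the pattern of rescaling algorithms for conic feasibility \cite{DVZ20}; see also \cite{DHHW22}. The telescoping of leverage scores that we use is familiar from online Newton methods \cite{HAK07}. Hyperbolic cosine potentials go back to balancing games \cite{Spe77}, and \cite{CLS19} use them to tolerate errors in interior point methods.

\head{Sketches and Adaptivity.}
Layered data structures for cutting plane methods appear in \cite{JLSW20}. Checking the output of a sketch exactly, so that it reveals nothing, is a device from \cite{BLSS20}. Protecting reused randomness by noise or by short descriptions comes from adaptive data analysis \cite{DFH15} and robust streaming \cite{HKM20}.

\head{Gaussian Smoothing.}
Querying at Gaussian perturbations of a point is standard in parallel convex optimization \cite{DBW12,BJL19}. The Euclidean norm example above is in the spirit of the wall function of \cite{BJL19}.

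\section{Preliminaries}

We write $\|x\|_M^2=x^\top Mx$. Given $x$, a separation oracle for $K$ either reports that $x\in K$ or returns $g\neq0$ with $\ip g{x'-x}\ge0$ for all $x'\in K$. If $0\in K$, the recession cone of $K$ is the set of $x$ with $sx\in K$ for all $s\ge0$. Every returned vector has nonnegative inner product with every vector of this cone. Real arithmetic, comparisons, square roots, exponentials and standard Gaussian samples have unit cost. Matrix products of shape $p\times p\times\sqrt p$, in any order, cost $p^{\omega_*+o(1)}$.

We use Gaussian concentration in the following form. If $\zeta\sim\cN(0,I_n)$ and a set has Gaussian measure at least $1/2$, then $\zeta$ is at distance $s$ or more from it with probability at most $e^{-s^2/2}$. The same bound holds for the event $\|\zeta\|\ge\sqrt n+s$.

Below, $\mu$ is a sufficiently large integer and $\eta=1/\mu$. For a power of two $d$, a \emph{halving sketch} is a $d\times 2d$ matrix $S=\sqrt2\,\Pi FD$. Here $D$ is a diagonal matrix of random signs, $F$ is the orthogonal Hadamard matrix, and $\Pi$ selects a uniformly random set of $d$ rows. We have $\|S\|=\sqrt2$, and $Sx$ can be computed in $O(d\log d)$ operations. We say that $S$ \emph{embeds} a subspace if it preserves all norms in it within a factor $1\pm\eta$.

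\begin{lemma}[Halving sketches]\label{lem:sketch}
Let $\mu^9\le d\le e^\mu$. With probability at least $1-e^{-\mu}$, the choice of $\Pi$ has the following property. For each fixed subspace of dimension at most $d/\mu^8$, the probability over $D$ that $S$ fails to embed it is at most $\exp(-d/\mu^8)$.
\end{lemma}

\begin{lemma}[Hiding]\label{lem:hide}
A process has a random secret $D$ and independent private randomness, and makes at most $k$ queries. Before each query, and once more when it stops, it publishes a label from a set of size at most $e^h$. Its transcript consists of the labels, queries and replies, and each reply depends only on the transcript so far. Suppose that before each query the transcript determines a point $\nu$ and a positive definite matrix $\Sigma$, and that the query is drawn from $\cN(\nu',\Sigma)$ for some $\nu'$ with $\|\nu'-\nu\|^2_{\Sigma^{-1}}\le h$.

Let $\mathcal B$ be a set of pairs of a secret and a transcript, with $\Pr_D[(D,\mathcal T)\in\mathcal B]\le q$ for every fixed transcript $\mathcal T$. Then the process ends in $\mathcal B$ with probability at most $\sqrt q\,e^{(k+1)h}$.
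\end{lemma}

Both lemmas are proved in Appendix~\ref{sec:app}.

\section{Our Algorithm}

We solve the following problem, to which Section~\ref{sec:reduce} reduces minimization.

\begin{theorem}\label{thm:escape}
Let $K\subseteq\R^n$ be a convex set that contains $B(0,1)$ and is given by a separation oracle, and let $0<r<1/2$. There is an algorithm that either reports failure or returns a point of $K$ of norm at least $1/r$. It uses $n\,\polylog(n/r)$ oracle calls and $n^{1/2+\omega_*+o(1)}\polylog(n/r)$ further operations. If
\begin{equation}\label{eq:promise}
\text{the recession cone of $K$ contains a ball $B(x^*,r)$ with $\|x^*\|\le1$,}
\end{equation}
then it fails with probability at most $(r/n)^{10}$.
\end{theorem}

For a large constant $C$, set
\[
\mu=\lceil C\log(n/r)\rceil,\qquad \eta=1/\mu,\qquad \tau=\mu^{-3},\qquad J=\lceil4\mu\sqrt n\,\rceil .
\]
Let $N$ be the least power of four that is at least $\mu^5n$, and let $\kappa$ be the least power of two that is at least $\mu^{12}$. Put $b=\sqrt N$ and $L=\log_2b$. Constants hidden in $O(\cdot)$ and $\Omega(\cdot)$ do not depend on $C$. By increasing $C$ we may make $\mu$ exceed any such constant and make $(\log N)/\mu$ as small as we like.

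\subsection{Main Building Block}

\head{Rows and Loads.}
The algorithm keeps a matrix $A$ with rows $a_1,\dots,a_m$, and a \emph{load} $y_k\in\R$ for each row. Let $M=A^\top A$, and call $\ell_k=\|a_k\|^2_{M^{-1}}$ the leverage of row $k$. The \emph{initial rows} are $\mu^3$ copies of $\mu^{-3/2}e_i$ for each $i$, with load $0$, so initially $M=I$. All later rows are \emph{cuts}, that is, positive multiples of vectors returned by the oracle. We maintain
\begin{equation}\label{eq:inv}
\sum_k y_ka_k=\mu\sum_{k\text{ a cut}}a_k,\qquad\qquad \ell_k\le\tau\ \text{ for all }k .
\end{equation}
The potential is $\Phi=\sum_k\phi_k$, where
\[
\phi_k=\eta\cosh(y_k)\,e^{\ell_k/\tau},\qquad \phi'_k=\eta\sinh(y_k)\,e^{\ell_k/\tau}.
\]
We also keep a center $v$ and a width $\sigma$, initially $v=0$ and $\sigma=1/(4\sqrt n)$.

\head{Blocks.}
The run is divided into blocks. During a block, $A,M,\phi_k,\phi_k'$ refer to the \emph{old} rows, those present at its start. The \emph{new} rows are the cuts $g_1,\dots,g_t$ found so far in the block. They form the columns of a matrix $G$ and have loads $z\in\R^t$. Define
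\[
M_t=M+GG^\top,\qquad Y=G(\mu\mathbf 1-z),\qquad x=(AM^{-1}Y,\ z)\in\R^{m+t}.
\]
When the block ends, we add $x_k$ to the load of each old row and append the new rows with loads $z$. Since $A^\top AM^{-1}Y=Y$, this preserves the identity in \eqref{eq:inv}.

\head{The Block Potential.}
Let $W_k=1+\phi_k$ for an old row and $W_k=1$ for a new row. Row $k$ carries the penalty
\[
H_k=512\,W_k\sum_{p=0}^{p_k}4^p\,(x_k-c_{k,p})^2 .
\]
Initially $p_k=0$ and $c_{k,0}=0$. Whenever an update makes $|x_k|\ge p_k+1$, we increase $p_k$ by one and let the new center $c_{k,p_k}$ be the current value of $x_k$. We call this a \emph{crossing}. A crossing changes neither the value nor the gradient of $H_k$. The block potential is
\[
\Psi=\sum_{k\text{ old}}\phi_k'x_k+H,\qquad\text{where } H=\sum_kH_k .
\]

\begin{lemma}[End of a block]\label{lem:block}
Suppose every update in a block changes each $x_k$ by at most $1/2$, and every new row has leverage at most $\tau$ when added. Let $\Delta_k\in[0,\tau]$ be the amount by which the leverage of row $k$ drops during the block. If the block is ended now, the new potential $\Phi^+$ satisfies
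\[
\Phi^++\frac H2+\frac1{6\tau}\sum_{k\text{ old}}\phi_k\Delta_k\ \le\ \Phi+\Psi+3\eta t .
\]
Moreover, if $p_k\ge1$ then $H_k\ge16W_k4^{p_k}$. Hence the coefficients in $H_k$ always sum to at most $512W_k+43H_k$.
\end{lemma}

The proof is a direct calculation, deferred to Appendix~\ref{sec:app}.

\subsection{The Sketched Potential and the Iteration}

Let $T_0$ be the matrix with rows $\sqrt{512W_k}\,a_k^\top M^{-1}$ for old $k$. Then $H=\|T_0Y\|^2+H_{\rm ex}$, where $H_{\rm ex}$ collects the penalties of new rows and the terms created by crossings. We will handle $H_{\rm ex}$ explicitly and sketch $T_0$.

\head{Sketches.}
We will show that $\sum_{k\text{ old}}W_k\le2N$. Let $T_0^{(i)}$ consist of the rows of $T_0$ with $2^i\le W_k<2^{i+1}$, padded with zero rows to exactly $2N/2^i$ rows. There are at most $\mu$ such \emph{buckets}. For each \emph{level} $j=1,\dots,L$ put $d_j=\kappa N/2^j$ and
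\[
T_j^{(i)}=(1+3\eta)\,S_j^{(i)}\,T_{j-1}^{(i)} .
\]
Here $S_j^{(i)}$ is the identity if $2N/2^i\le d_j$. Otherwise it is a $d_j\times2d_j$ halving sketch, and we call the pair $(i,j)$ \emph{sketched}. Let $T_j$ be the stack of the matrices $T_j^{(i)}$.

Each level $j$ also has an anchor $Y_j$. To \emph{refresh} level $j$ is to set $Y_j$ to the current $Y$ and draw the matrices $S_j^{(i)}$ anew. Whenever a level is refreshed, so are all larger levels. All levels are refreshed at the start of a block.

\head{The Surrogate.}
The algorithm works with
\begin{equation}\label{eq:sur}
\wPsi=\Psi+\sum_{j=1}^L\Big(\|T_j(Y-Y_j)\|^2-\|T_{j-1}(Y-Y_j)\|^2\Big).
\end{equation}
We view $\wPsi$ as a quadratic function of independent variables $(Y,z)$. Its homogeneous quadratic part $Q$ is $\|T_LY\|^2$ plus that of $H_{\rm ex}$. With $Y_0=0$, $Y_{L+1}=Y$ and $u_0=M^{-1}A^\top\phi'$, its gradient in $Y$ is
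\begin{equation}\label{eq:u}
u=u_0+2\sum_{j=0}^LT_j^\top T_j\,(Y_{j+1}-Y_j)+\nabla_YH_{\rm ex}.
\end{equation}
Adding $\delta$ to the loads $z$ moves $(Y,z)$ by $(-G\delta,\delta)$.

\head{One Iteration.}
Crossings are processed after each change of $(Y,z)$. Let $\sigma'=(1+1/\sqrt n)\sigma$.
\begin{enumerate}
\item Find the $\delta$ that minimizes $\wPsi(Y-G\delta,z+\delta)$. If $Q(-G\delta,\delta)\le\eta$, add $\delta$ to $z$. Otherwise scale $\delta$ down until $Q(-G\delta,\delta)=\eta$, add it to $z$, and go to Step 4. In the second case the iteration is \emph{truncated}.
\item Query the oracle at up to $\mu$ points $v+\sigma'(\mu u+\xi)$, with independent $\xi\sim\cN(0,M_t^{-1})$, stopping at the first point outside $K$. If all $\mu$ points lie in $K$, make a \emph{move}: set $v\gets v+\sigma'\mu u$ and $\sigma\gets\sigma'$, and end the block.
\item Otherwise the oracle has returned a vector $g$. Scale it by a power of two so that
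\[
\lambda:=\min_\delta Q(g-G\delta,\delta)\in(\tau/4,\tau].
\]
For the minimizing $\delta$, add $\mu\delta$ to $z$, and append $g$ as a new row with load $0$. This adds $\mu(g-G\delta)$ to $Y$.
\item The block is \emph{full} if its number of iterations plus $\|T_LY\|^2+H_{\rm ex}$ is at least $b$. In that case end it. Level $j$ is \emph{full} if the number of iterations since its last refresh plus $\|T_L(Y-Y_j)\|^2$ is at least $b/2^j$. Level $L$ is always full. Refresh the smallest full level and all larger ones.
\end{enumerate}

After $J$ moves, the algorithm queries $\mu$ samples from $\cN(v,\sigma^2M^{-1})$. It returns one that lies in $K$ and has norm at least $1/r$, and reports failure if there is none. It also reports failure if a block would start with more than $N/2$ rows or with $\Phi>N$, or if it exceeds the resource bounds established below.

\section{Analysis}

In Sections~\ref{sec:count} and~\ref{sec:good} we assume that the vectors $\xi$ are drawn exactly and that all crossings are found. Section~\ref{sec:time} implements both. Call a run \emph{good} as long as the following conditions hold.
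\begin{itemize}
\item[(G1)] Each current halving sketch $S_j^{(i)}$ embeds the image under $T_{j-1}^{(i)}$ of the span of the vectors returned by the oracle in this block.
\item[(G2)] After each move, $\Pr[v+\sigma\xi\in K]\ge0.9$ for $\xi\sim\cN(0,M_t^{-1})$.
\item[(G3)] Each vector $g$ returned in Step 2 satisfies $\mu\ip gu\le3\sqrt\mu\,\|g\|_{M_t^{-1}}$.
\end{itemize}

\subsection{Good Runs Are Short}\label{sec:count}

\begin{lemma}\label{lem:count}
While a run is good, the following hold.
\begin{enumerate}
\item[(a)] The hypotheses of Lemma~\ref{lem:block} are satisfied, $H\le4b$, and $\Phi\le10\eta N$.
\item[(b)] There are $O(N)$ iterations and $O(b)$ blocks, and level $j$ is refreshed $O(2^jb)$ times.
\item[(c)] Under \eqref{eq:promise}, at the end of each block $M\preceq e^\mu I$ and there are at most $N/2$ rows.
\end{enumerate}
\end{lemma}

\begin{proof}
By (G1), every $w$ in the span of the block's cuts satisfies
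\begin{equation}\label{eq:emb}
(1+\eta)\|T_{j-1}w\|\le\|T_jw\|\le(1+5\eta)\|T_{j-1}w\|,\qquad\text{so}\qquad \|T_0w\|\le\|T_Lw\|\le e^5\|T_0w\| .
\end{equation}
Thus on all directions that we use, $Q$ lies between the quadratic part of $H$ and $e^{10}$ times it.

\head{Part (a).}
Steps 1 and 3 move $(Y,z)$ by vectors on which $Q$ is at most $\eta=\mu^2\tau$. So each changes every $x_k$ by at most $1/2$, and changes $\sqrt H$ by at most $\sqrt\eta$. An iteration starts with $H<b$, so $H\le4b$ throughout. For a cut $g$ we use the identity
\begin{equation}\label{eq:ridge}
\|g\|^2_{M_t^{-1}}=\min_\delta\ \|g-G\delta\|^2_{M^{-1}}+\|\delta\|^2 ,
\end{equation}
where the minimum is attained at $\delta=G^\top M_t^{-1}g$. It gives $\|g\|^2_{M_t^{-1}}\le\lambda\le\tau$. Leverages only decrease as rows are added, so \eqref{eq:inv} is maintained.

We now follow $\wPsi$, which is $0$ at the start of a block.
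\begin{itemize}
\item Step 1 does not increase it, and a truncated iteration lowers it by at least $\eta$.
\item In Step 3 the derivative of $\wPsi$ along every direction $(-G\delta,\delta)$ is zero, by Step 1. So $\wPsi$ changes by $\mu\ip ug+\mu^2\lambda$. By (G3) this is at most $3\sqrt{\mu\tau}+\eta=4\eta$.
\item By \eqref{eq:emb}, the $j$th summand in \eqref{eq:sur} is at least $\Omega(\eta)\|T_L(Y-Y_j)\|^2\ge0$. Refreshing level $j$ resets it to zero. In particular $\Psi\le\wPsi$.
\end{itemize}
Let $\mathcal D$ be the sum of all decreases of $\wPsi$ in truncated iterations and refreshes, plus the sum over blocks of $H/2+\sum_{k\text{ old}}\phi_k\Delta_k/(6\tau)$. For this purpose regard the current block as ended. Let $c\le N$ be the number of cuts so far. The initial potential is $e\mu^2n$, so Lemma~\ref{lem:block} gives
\begin{equation}\label{eq:budget}
\Phi+\mathcal D\ \le\ e\mu^2n+7\eta c\ \le\ 10\eta N .
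\end{equation}
This proves (a). It also shows that $\sum_{k\text{ old}}W_k\le2N$.

\head{Part (b).}
By \eqref{eq:budget} at most $10N$ iterations are truncated. Every other iteration yields a cut or a move, so there are $O(N)$ iterations. A full block has had at least $b/2$ iterations or has $H=\Omega(b)$. Hence there are $O(N/b)+J=O(b)$ blocks. A full level $j$ has had at least $b/2^{j+1}$ iterations since its last refresh, or its refresh contributes $\Omega(\eta b/2^j)$ to $\mathcal D$. So level $j$ triggers $O(2^jb)$ refreshes. Summing over the smaller levels and the blocks gives the claim.

\head{Part (c).}
By (a), $\cosh y_k\le10N$ at the end of each block, so $|y_k|\le\mu/2$. Rewrite \eqref{eq:inv} as
\[
\sum_{k\text{ a cut}}(\mu-y_k)\,a_k=\sum_{k\text{ initial}}y_ka_k .
\]
The outer products of the initial rows sum to $I$, so the right side has norm at most $\frac\mu2\sqrt N$. By \eqref{eq:promise}, every cut has $\ip{a_k}{x^*}\ge r\|a_k\|$. Taking the inner product with $x^*$ shows that the norms of the cuts sum to at most $\sqrt N/r$. Therefore $M\preceq(1+N/r^2)I\preceq e^\mu I$.

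It remains to count cuts. Consider the $s$th cut of a block. Let $\lambda_s$ be its value in Step 3, and put $h_s=M_{s-1}^{-1}g_s$ and $\rho_s=\ip{g_s}{h_s}\le\tau$. The minimizer in \eqref{eq:ridge} gives a direction along which $x_k$ changes by $\ip{a_k}{h_s}$, for each row $k$ that precedes $g_s$. The squares of these numbers sum to $\rho_s$. Adding $g_s$ multiplies the determinant by $1+\rho_s$ and lowers $\ell_k$ by $\ip{a_k}{h_s}^2/(1+\rho_s)$. So for each $k$, the sum of $\ip{a_k}{h_s}^2$ over the later cuts $g_s$ of the block is at most $2\Delta_k\le2\tau$.

Use these directions to bound each $\lambda_s$, and use Lemma~\ref{lem:block} at the end of the block to bound the coefficients of $H$. This gives
\[
\frac{\tau t}4\le\sum_s\lambda_s\le O\Big(\sum_s\rho_s+\sum_{k\text{ old}}\phi_k\Delta_k+\tau H\Big).
\]
Sum over the blocks and apply the first inequality of \eqref{eq:budget}:
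\[
\tau c\le O(\log\det M)+O(\tau\mathcal D)\le O(\mu n)+O(\tau\eta c).
\]
Since $\eta$ is small, $c=O(\mu^4n)$. With the $\mu^3n$ initial rows, this is less than $N/2$.
\end{proof}

\subsection{Runs Are Good with High Probability}\label{sec:good}

\begin{lemma}\label{lem:good}
The run is good throughout with probability $1-e^{-\Omega(\mu)}$.
\end{lemma}

\begin{proof}
Stop the run when one of (G1)--(G3) first fails. By Lemma~\ref{lem:count}, the stopped run makes $N^{O(1)}$ queries and draws $N^{O(1)}$ sketches. It suffices to show that each of them causes a failure with probability $e^{-\Omega(\mu)}$.

\head{Conditions (G2) and (G3).}
If a query in Step 2 lies in $K$ with probability less than $0.9$, then a move follows with probability at most $0.9^\mu$. This handles (G2). The inequality in (G2) also holds at the start of the run, by Markov's inequality.

It persists, with $0.8$ in place of $0.9$, when rows are added. Indeed, if $M''\succeq M'$, a sample of $\cN(0,M'^{-1})$ can be written as $\xi+\xi'$, with $\xi\sim\cN(0,M''^{-1})$ and an independent centered Gaussian $\xi'$. Both points $v+\sigma(\xi\pm\xi')$ lie in $K$ with probability at least $0.8$, and then so does their midpoint.

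Now write the noise of a query as $\xi=M_t^{-1/2}\zeta$. With probability $1-e^{-\Omega(\mu)}$ we have $\|\zeta\|\le\sqrt n+\sqrt\mu$, and there is a $\zeta'$ with $\|\zeta'-\zeta\|\le\sqrt\mu$ and $v+\sigma M_t^{-1/2}\zeta'\in K$. If the oracle returns $g$, comparing this point with the query gives
\[
\sigma'\mu\ip gu\le\ip g{M_t^{-1/2}(\sigma\zeta'-\sigma'\zeta)}\le\sigma\|g\|_{M_t^{-1}}\Big(\sqrt\mu+\frac{\|\zeta\|}{\sqrt n}\Big)\le3\sigma\sqrt\mu\,\|g\|_{M_t^{-1}} .
\]
This is (G3).

\head{Where the Queries Are Centered.}
Consider Step 2 in a good run, and let $E$ be the span of the following vectors:
\begin{itemize}
\item $M^{-1}g_s$ and $(T_0^{(i)})^\top T_0^{(i)}g_s$, for all new rows $g_s$ and all buckets $i$;
\item $M^{-1}a_k$, for all old rows with $p_k\ge1$.
\end{itemize}
Since $H\le4b$, at most $b$ old rows have $p_k\ge1$. So $\dim E=O(\mu b)$. We claim that
\begin{equation}\label{eq:close}
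\|u\|_{M_t}\le N^{O(1)},\qquad\text{and $u$ is within $M_t$-distance $\sqrt b/\mu$ of $u_0+E$.}
\end{equation}

At the start of the iteration, each level $j\ge1$ was either just refreshed or not full. By \eqref{eq:emb}, and since Step 1 moves little, $\|T_j(Y-Y_j)\|^2=O(b/2^j)$. This also holds for $j=0$. Using \eqref{eq:emb} again and the triangle inequality,
\[
\|T_j(Y_{j+1}-Y_j)\|^2=O(b/2^j)\qquad\text{for }0\le j\le L .
\]

Split the sum in \eqref{eq:u} by buckets. Each vector $Y_{j+1}-Y_j$ is a combination of new rows. So the terms of unsketched pairs $(i,j)$ lie in $E$, and so does $\nabla_YH_{\rm ex}$.

For the sketched pairs, note that $\|M^{-1}A^\top\alpha\|_M\le\|\alpha\|$ for all $\alpha$, so $\|(T_0^{(i)})^\top\alpha\|_M^2\le O(2^i)\|\alpha\|^2$. Each halving doubles this bound, and the factors $1+3\eta$ contribute $O(1)$ in total. Bucket $i$ is halved from $2N/2^i$ rows to $d_j$ rows, so
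\[
\|(T_j^{(i)})^\top\alpha\|_M^2\le O(N/d_j)\|\alpha\|^2=O(2^j/\kappa)\|\alpha\|^2 .
\]
There are at most $\mu^2$ sketched pairs. Their terms therefore sum to a vector $w$ with $\|w\|_M=O(\mu^2\sqrt{b/\kappa})\le\sqrt b/\mu$. Subtract from $w$ its $M$-orthogonal projection on the span of the $M^{-1}g_s$, which lies in $E$. The remainder $w'$ has $G^\top w'=0$, so $\|w'\|_{M_t}=\|w'\|_M\le\sqrt b/\mu$. This proves the second part of \eqref{eq:close}.

For the first part, every term of \eqref{eq:u} has $M$-norm $N^{O(1)}$, by the bounds above and those on $\Phi$ and $H$. Also, by Step 1, $G^\top u$ equals the gradient of $H_{\rm ex}$ in $z$, which has norm $N^{O(1)}$.

\head{Condition (G1).}
Fix one draw of a halving sketch $S_j^{(i)}$. Condition on the past, including $T_{j-1}$, and on its matrix $\Pi$ having the property in Lemma~\ref{lem:sketch}. We apply Lemma~\ref{lem:hide} to the period during which this sketch is current. The secret is its sign matrix $D$, and all other sketches drawn from now on count as private randomness. The period contains $k\le\mu b/2^j$ queries. Before each query we publish a label with three parts.
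\begin{itemize}
\item The scale chosen for the cut added since the previous query, if any. By \eqref{eq:ridge} and Lemma~\ref{lem:block}, $\lambda$ is within a factor $N^{O(1)}$ of $\|g\|^2_{M_t^{-1}}$. So the earlier transcript leaves $O(\mu)$ possible powers of two. The transcript now determines $M_t$.
\item The set of old rows with $p_k\ge1$. There are $e^{O(\mu b)}$ possibilities. The transcript now determines $E$.
\item The point $\hat u$ closest to $u$ in a canonical $\eta$-net, in the $M_t$-norm, of the part of $u_0+E$ of norm $N^{O(1)}$. There are $e^{O(\mu^2b)}$ possibilities.
\end{itemize}
Take $\nu=v+\sigma'\mu\hat u$ and $\Sigma=\sigma'^2M_t^{-1}$. By \eqref{eq:close}, the true mean of the query is within distance $\sqrt b+1$ of $\nu$ in the $\Sigma^{-1}$-norm. So Lemma~\ref{lem:hide} applies with $h=O(\mu^2b)$.

A complete transcript determines the subspace to be embedded, which has dimension at most $b\le d_j/\mu^8$. For a fixed transcript, the sketch fails with probability at most $q=\exp(-d_j/\mu^8)\le\exp(-\mu^4b^2/2^j)$. In the actual run it therefore fails with probability at most
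\[
\exp\Big(-\frac{\mu^4b^2}{2^{j+1}}+O\Big(\frac{\mu^3b^2}{2^j}\Big)\Big)\le e^{-\mu}.\qedhere
\]
\end{proof}

\subsection{Running Time}\label{sec:time}

\begin{lemma}\label{lem:time}
With an additional failure probability $e^{-\Omega(\mu)}$, a good run can be implemented in $n^{1/2+\omega_*+o(1)}\mu^{O(1)}$ operations.
\end{lemma}

\begin{proof}
Here $\Ot(\cdot)$ hides powers of $\mu$, so $N=\Ot(n)$ and $b=\Ot(\sqrt n)$.

\head{Work per Block.}
We store $M^{-1}$ and $M^{-1}A^\top$, from which $T_0$, $u_0$ and the leverages are obtained in $\Ot(n^2)$ operations. At the end of a block we update both matrices by the Woodbury formula. At the start of a block we compute two more objects:
\begin{itemize}
\item a pool of $(\mu+1)b$ independent samples from $\cN(0,M^{-1})$, by multiplying $M^{-1}A^\top$ by a standard Gaussian matrix;
\item the product $S'AM^{-1}$, where $S'$ has $d'=\mu^2b$ rows and independent $\cN(0,1/d')$ entries.
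\end{itemize}
Each matrix product here has two dimensions $\Ot(n)$ and one dimension $\Ot(\sqrt n)$. Over $O(b)$ blocks the cost is $\Ot(n^{1/2+\omega_*+o(1)})$.

\head{Gaussian Samples.}
Step 2 takes its vectors $\xi$ from the pool and discards them. When a cut $g$ is added, we update the remaining pool $\xi_1,\dots,\xi_p$ as follows. Draw independent standard Gaussians $\gamma_i$ and compute $\theta_i=\ip g{\xi_i}-\gamma_i$. Then
\[
\xi_i=\xi_i'+\theta_i\,\frac{M_t^{-1}g}{1+\|g\|^2_{M_t^{-1}}},
\]
where the $\xi'_i$ are independent samples from $\cN(0,M_{t+1}^{-1})$, independent of $\theta$. Take a Householder reflection of $\R^p$ that maps $\theta$ to a multiple of $e_1$, apply it to the list $(\xi_i)$, and discard the first vector. The other $p-1$ vectors are orthonormal combinations of the $\xi_i'$. They are therefore independent samples from $\cN(0,M_{t+1}^{-1})$. This costs $O(np)=\Ot(n^{3/2})$.

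\head{Crossings.}
The values $x_k$ of the new rows are stored. For the old rows, let $X=AM^{-1}Y$, so that $\|X\|^2\le H\le4b$. After each update we compute $S'^\top(S'X)$ in $\Ot(n^{3/2})$ operations. For a fixed $X$, the Johnson--Lindenstrauss lemma shows that each coordinate is within $O(\|X\|\sqrt{\mu/d'})\le1/4$ of $X_k$, with probability $1-e^{-\Omega(\mu)}$. We compute $X_k$ exactly for the $O(b)$ rows whose estimate is at least $1/2$ in absolute value. This finds all crossings. The run with exact detection does not depend on $S'$, so a union bound over its updates applies.

\head{Refreshes.}
The matrix $T_j$ has $\Ot(n/2^j)$ rows. At a refresh of level $j$, we compute $T_j$ from $T_{j-1}$ by fast Hadamard transforms. We also compute and store the term of index $j-1$ in \eqref{eq:u}. Both take $\Ot(n^2/2^j)$ operations.

We further compute $T_jG$ by applying the sketches to $T_{j-1}G$. The only columns of $T_{j-1}G$ not already stored belong to cuts added since the previous refresh of level $j$, and there are at most $b/2^j$ of them. Put $p=N/2^j$, so that $b/2^j\le\sqrt p$. The missing columns can be obtained from $\Ot(n/p)$ products of shape $p\times p\times\sqrt p$. So a refresh of level $j$ costs $\Ot(n^{\omega_*+o(1)}/2^j)$. By Lemma~\ref{lem:count}(b), all refreshes together cost $\Ot(n^{1/2+\omega_*+o(1)})$.

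\head{Work per Iteration.}
At most $b$ old rows in a block have $p_k\ge1$. We store the inner products of their vectors $M^{-1}a_k$ with the new rows, at a cost of $O(nb^2)$ per block. With these and $T_LG$, Steps 1 and 3 are least squares problems with at most $b$ unknowns and $\Ot(b)$ terms. They cost $\Ot(b^3+nb)$. Computing $u$ and performing the tests in Step 4 cost $\Ot(nb)$. The $O(N)$ iterations thus cost $\Ot(n^{5/2})$ in total.
\end{proof}

\subsection{Proofs of the Main Theorems}\label{sec:reduce}

\begin{proof}[Proof of Theorem~\ref{thm:escape}]
A good run makes $O(\mu N)$ oracle calls by Lemma~\ref{lem:count}, and Lemma~\ref{lem:time} bounds its cost. Assume \eqref{eq:promise}. By Lemma~\ref{lem:count}, a good run completes $J$ moves and ends with $M\preceq e^\mu I$. At that point $\sigma\ge e^{2\mu}/(4\sqrt n)$, so each coordinate of a final sample has standard deviation at least $e^\mu$. The sample has norm less than $1/r$ with probability at most $0.1$. By (G2), it lies in $K$ with probability at least $0.9$. Together with Lemma~\ref{lem:good}, the total failure probability is $e^{-\Omega(\mu)}\le(r/n)^{10}$.
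\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
It suffices to achieve error $3\eps$. For $\theta\in[-1,1]$ let
\[
K_\theta=\big\{(x,s)\in\R^{n+1}:\ s>0,\ \ x/s\in P,\ \ s\,(f(x/s)-\theta)\le8\big\}.
\]
This set is convex and contains the unit ball around $(0,3)$, which we take as the origin. To separate a point $(x,s)\notin K_\theta$, put $w=x/s$ if $s>0$ and distinguish three cases.
\begin{itemize}
\item If $s\le0$, return $(0,1)$.
\item If the oracle for $P$ returns $a$ at $w$, return $(a,-\ip aw)$.
\item Otherwise take a subgradient $g$ at $w$ and return $-(g,\ f(w)-\ip gw-\theta)$.
\end{itemize}

We run Theorem~\ref{thm:escape} with $r=\eps/(32R^2)$. A returned point has $2Rs\ge\|(x,s)\|\ge1/r-3$. So $s\ge8/\eps$, and $f(x/s)\le\theta+\eps$.

Suppose now that $\theta\ge\inf f+\eps$. Take $w^*\in P$ with $f(w^*)\le\inf f+\eps/2$, and let $w'=(1-\eps/4)w^*$. By convexity, $B(w',\eps/4)$ lies in $P$ and $f\le\theta$ on it. The positive multiples of $(w,1)$, for $w$ in this ball, are recession directions of $K_\theta$. They include the ball of radius $\eps/(16R)$ around $(w',1)$, and $\|(w',1)\|\le2R$. Hence \eqref{eq:promise} holds, and the run succeeds with high probability.

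Binary search over $\theta$, with $O(\log(2/\eps))$ runs, now finds a point of value at most $\inf f+3\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sfm}]
The Lov\'asz extension $\hat f(x)=\int_0^1f(\{i:x_i\ge s\})\,ds$ is convex on $[0,1]^V$, and its minimum equals that of $f$. Its value and a subgradient can be computed with $n+1$ evaluations and $O(n\log n)$ operations \cite{Lov83}. Rescale the cube to $[-1,1]^V$ and apply Theorem~\ref{thm:convex} to $\hat f/U$, with $R=\sqrt n$ and $\eps=1/(2U)$. The best threshold set of the resulting point has value less than $\min f+1$. Since $f$ is integer-valued, this set is a minimizer.
\end{proof}

\appendix
\section{Deferred Proofs}\label{sec:app}

\begin{proof}[Proof of Lemma~\ref{lem:block}]
Fix a row and drop the index $k$. We have $|x|<p+1$. If $p\ge1$, the last two centers differ by at least $1/2$, because $i\le|c_i|\le i+1/2$ for each $i$. The corresponding two squares sum to at least $1/8$, so the penalty of the row satisfies $H_k\ge16W4^p$. The coefficients then sum to at most $683W4^p\le43H_k$.

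In all cases,
\[
W\,(e^{|x|}-1-|x|)\le H_k/4 .
\]
For $p=0$ this holds because the left side is at most $Wx^2$. For $p\ge1$ it holds because $e^{|x|}\le4^{p+1}$.

For an old row, let $\tilde\phi=\eta\cosh(y+x)e^{\ell/\tau}$. The addition formula for $\cosh$ gives
\[
\tilde\phi\le\phi+\phi'x+\phi\,(e^{|x|}-1-|x|)\le\phi+\phi'x+H_k/4 .
\]
The new potential of the row is $\phi^+=\tilde\phi e^{-\Delta/\tau}\le\tilde\phi-\tilde\phi\Delta/(2\tau)$. If $p=0$, then $\tilde\phi\ge\phi/3$. If $p\ge1$, then $\phi\Delta/(6\tau)\le W\le H_k/4$. Either way,
\[
\phi^++\frac{\phi\Delta}{6\tau}\le\phi+\phi'x+\frac{H_k}2 .
\]
A new row has $\phi^+\le3\eta\cosh x\le3\eta+H_k/2$. Summing over all rows proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sketch}]
Let $\delta_s$ be the restricted isometry constant of order $s$ of a matrix, that is, its largest distortion of the squared norm of an $s$-sparse unit vector. We use two known results.
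\begin{itemize}
\item Sample $d$ rows of $F$ independently and scale them by $\sqrt2$. If $d\ge C_0\delta^{-2}s\max\{\log^4(2d),\log(1/q)\}$ for an absolute constant $C_0$, then $\delta_s\le\delta$ with probability at least $1-q$ (\cite{RV08}; see \cite[Theorem 12.32]{FR13}).
\item If a matrix has $\delta_s\le\eps/4$ with $s\ge40\log(4p/q)$, then after its columns are given random signs it preserves the squared norms of $p$ fixed vectors within $1\pm\eps$, with probability at least $1-q$ \cite[Theorem 3.1]{KW11}.
\end{itemize}
Apply the first with $s=\lceil d/\mu^7\rceil$, $\delta=\eta/16$ and $q=e^{-3\mu}$. Since always $\delta_s\le2d$, we get $\mathbb E(\delta_s-\eta/16)^+\le2de^{-3\mu}$. The quantity $(\delta_s-\eta/16)^+$ is a convex function of the sum of the outer products of the sampled rows. So its expectation does not increase when we sample without replacement \cite{Hoe63,GN10}. By Markov's inequality, $\sqrt2\,\Pi F$ has $\delta_s\le\eta/8$ with probability at least $1-e^{-\mu}$.

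Now apply the second result with $\eps=\eta/2$ and $q=\exp(-d/\mu^8)$ to a $1/4$-net of the unit sphere of the subspace. The net has at most $9^{d/\mu^8}$ points. The distortion of a quadratic form on the sphere is at most twice its distortion on the net, so $S$ embeds the subspace.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hide}]
Let $\Pr'$ describe the same process with each query drawn from $\cN(\nu,\Sigma)$. The likelihood ratio of the original process to this one is a product of at most $k$ factors. Under $\Pr'$, each factor has conditional second moment $\exp(\|\nu'-\nu\|^2_{\Sigma^{-1}})\le e^h$. By Cauchy--Schwarz, $\Pr[\mathcal B]^2\le e^{kh}\Pr'[\mathcal B]$.

Fix one of the at most $e^{(k+1)h}$ sequences of labels. Generate a transcript by publishing these labels and drawing each query from $\cN(\nu,\Sigma)$. This transcript is independent of $D$, so the pair lies in $\mathcal B$ with probability at most $q$. If we use the same Gaussian variables as in $\Pr'$, the two transcripts agree whenever $\Pr'$ publishes this sequence. A union bound gives $\Pr'[\mathcal B]\le e^{(k+1)h}q$, and the lemma follows.
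\end{proof}

\end{document}
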